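\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand\bA{\mathbb{A}}
\newcommand\bF{\mathbb{F}}
\newcommand\bH{\mathbb{H}}
\newcommand\bQ{\mathbb{Q}}
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cY{\mathcal{Y}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\arccosh}{arccosh}
\newcommand{\runin}[1]{\medskip\noindent{\bf #1 }\nopagebreak}

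\begin{document}

\title[Totally geodesic divisors and branched covers]{Totally geodesic divisors, branched covers, and the finite quotients of Toledo's groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact Shimura variety of type $\SO(n,2)$ with $n\geq 30$ has no finite cover branched along a smooth totally geodesic divisor. Thus the Gromov--Thurston construction, which works for real and complex hyperbolic manifolds, cannot be carried out over these spaces in any degree. The same holds for all $n\geq4$ if the divisor has a collar of an explicit, universal width. In both cases this determines the profinite completion of Toledo's non-residually finite projective groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main results.}

Since the work of Mostow--Siu \cite{MS} and Gromov--Thurston \cite{GT}, branching a locally symmetric space along a totally geodesic submanifold of codimension two has been a basic source of nonpositively curved manifolds. The difficulty is to find a branched cover of finite degree. Gromov and Thurston found such covers of real hyperbolic manifolds, and Stover and Toledo \cite{ST} found them for ball quotients of every dimension.

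In higher rank the natural candidates are the Shimura varieties of type $\SO(n,2)$, which contain many totally geodesic divisors. Here Toledo \cite{To} discovered that the order of branching is bounded, and deduced that the fundamental group of a projective variety need not be residually finite. His method cannot exclude branching of order two. It therefore leaves open whether any branched covers exist, and what the finite quotients of his groups are. We answer both questions in large dimension.

\begin{theorem}\label{T:NoCovers}
Let $M$ be a compact Shimura variety of type $\SO(n,2)$ with $n\geq30$, and let $D\subset M$ be a smooth totally geodesic divisor. Then every finite cover of $M$ by a normal variety that is \'etale outside $D$ is \'etale.
\end{theorem}

Let us fix the terminology. Let $F\subset\bR$ be a totally real number field other than $\bQ$. Let $V$ be an $F$-vector space with a symmetric bilinear form $(\,,)$ that has signature $(n,2)$ on $V_\bR=V\otimes_F\bR$ and is positive definite at the other real places. The space $X$ of negative definite planes in $V_\bR$ is a Hermitian symmetric domain of complex dimension $n$. By a compact Shimura variety of type $\SO(n,2)$ we mean a quotient $M=\Gamma\backslash X$, where $\Gamma$ is any torsion-free arithmetic subgroup of $\SO(V)$ lying in the identity component of $\SO(V_\bR)$.

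A positive vector $y\in V$ defines a \emph{hyperplane}
$$X_y=\{x\in X: x\perp y\},$$
which is a totally geodesic complex hypersurface. A \emph{totally geodesic divisor} $D\subset M$ is the image of finitely many hyperplanes. We write $\cH$ for its preimage in $X$, and $S\subset V_\bR$ for the set of unit vectors $y$ with $X_y\subset\cH$. The divisor is smooth exactly when the hyperplanes in $\cH$ are pairwise disjoint. It need not be connected.

Theorem~\ref{T:NoCovers} is a case of the following.

\begin{theorem}[Main theorem]\label{T:main}
Let $D\subset M$ be a smooth totally geodesic divisor, and assume one of the following.
\begin{enumerate}[label=(\Alph*)]
\item\label{Large} $n\geq30$.
\item\label{Wide} $n\geq4$, and $|(y,z)|\geq\cosh4$ for all $y,z\in S$ with $y\neq\pm z$.
\end{enumerate}
Then every finite covering space of $M-D$ extends to a covering space of $M$. Equivalently, $\pi_1(M-D)\to\pi_1(M)$ induces an isomorphism of profinite completions.
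\end{theorem}

Condition \ref{Wide} says that $D$ has an embedded tubular neighborhood of radius $2$, for a suitable scaling of the metric. For the standard examples over $\bQ(\sqrt2)$ it holds at every congruence level $N\geq4$; see Section~\ref{SS:Example}. The smoothness of $D$ cannot be dropped, by Remark~\ref{R:Smooth}.

\begin{corollary}\label{C:main}
Under the assumptions of Theorem~\ref{T:main}:
\begin{enumerate}
\item The intersection of the finite index subgroups of $\pi_1(M-D)$ is the whole kernel $\pi_1(X-\cH)$ of the map to $\Gamma$.
\item Every local system of finite-dimensional vector spaces on $M-D$, over any field, extends to $M$.
\item For every finite covering space $M'\to M$ and every prime $p$, the components of the preimage of $D$ have linearly independent classes in $H^2(M';\bF_p)$.
\end{enumerate}
\end{corollary}

\subsection{The proof}

\runin{Why the known argument stops.} The boundary of a tubular neighborhood of $D$ is a circle bundle. The fundamental group of each component is a central extension of a lattice in $\SO(n-1,2)$, with the meridian generating the kernel. Toledo's argument shows that a power of the meridian dies in every finite quotient of this group. The meridian itself can survive, because of the metaplectic double cover. To go further one has to use the relative position of several hyperplanes.

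\runin{Strips.} Two disjoint hyperplanes are joined by a family of parallel shortest segments. This family is parametrized by a real hyperbolic space, and sweeps out a strip $\bH^{n-1}\times[0,d]$. A third hyperplane may cut through the strip, and then it projects to a wall in $\bH^{n-1}$. We choose the shortest strip that is cut at all, and show that its walls are pairwise disjoint.

Now suppose we have a finite cover branched along $D$. Transport along the segments matches the sheets over one end of the strip with the sheets over the other. This matching changes each time a wall is passed. So the walls disconnect a certain closed hyperbolic manifold $\Sigma$.

\runin{Two eigenvalue estimates.} Each end of the strip lies in a hyperplane, whose stabilizer has the congruence subgroup property. This does not quite make $\Sigma$ a congruence manifold, again because of the metaplectic cover. But the metaplectic obstruction vanishes on totally geodesic surfaces, and that is enough to give $\lambda_1(\Sigma)\geq(n-1)/9$. On the other hand, in large dimension most of an embedded totally geodesic hypersurface has a collar of definite width. If the hypersurface separates, this forces $\lambda_1(\Sigma)$ to be smaller.

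\runin{Architecture.} Section~\ref{S:Background} lists the arithmetic theorems that we use. Section~\ref{S:Strips} finds the strip, and Section~\ref{S:Ends} studies covers near its ends. Section~\ref{S:Separating} contains the two eigenvalue estimates and concerns only real hyperbolic manifolds. We combine these in Section~\ref{S:Final}.

\subsection{Previous work}

Toledo \cite{To} showed, for even $n\geq4$, that groups $\pi_1(M-D)$ as above are fundamental groups of smooth projective varieties, and that the eighth power of a meridian dies in all their finite quotients. He relied on Raghunathan's theorem \cite{Ra} on lattices in covers of $\Spin(n,2)$, which follows Deligne \cite{De}. Recently Hu and Wu \cite{HW} used these ideas, with $n=4$, to construct projective surfaces with infinite fundamental group and trivial profinite completion. They show that the square of the meridian dies \cite[Lemma 3]{HW}, and this is the best earlier bound we know. These bounds do not determine the profinite completion, since an infinite normal subgroup generated by meridians remains after their squares are killed. We do not use them, although our proof rests on the same results about congruence subgroups.

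Several of our tools are borrowed. Intersecting special cycles with products of real hyperbolic spaces goes back to Millson and Raghunathan \cite{MR}. Obtaining a spectral gap by restriction to a smaller group is the method of Burger and Sarnak \cite{BS}. Lubotzky \cite{Lu} played the spectral gap of congruence covers against totally geodesic hypersurfaces. Our collar estimate uses Basmajian's disjoint balls \cite{Ba}, and is close in spirit to Miyamoto's volume bounds \cite{Mi}.

\subsection{Questions.}

We have not optimized the constants $30$ and $4$. However, our collar estimate is too weak in small dimension, and we do not know the answer to the following.

\begin{question}
Does Theorem~\ref{T:NoCovers} hold for $4\leq n\leq29$?
\end{question}

Our proof says nothing when $n\leq3$. It also leaves open the most natural case of a singular divisor.

\begin{question}
Does Theorem~\ref{T:NoCovers} hold, for large $n$, if the hyperplanes in $\cH$ are allowed to meet orthogonally?
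\end{question}

\section{Background on arithmetic groups}\label{S:Background}

In this section we fix notation and state four known theorems. A general reference for the first three is \cite[Chapter 9]{PlR}.

Signatures always refer to the given embedding $F\subset\bR$. Since $F\neq\bQ$, every subspace $W\subset V$ is anisotropic, and in particular nondegenerate. We let $\Spin(W)$ act trivially on $W^\perp$, and we write $\Gamma_W$ for the group of elements of $\Spin(W)(F)$ whose image in $\SO(V)$ lies in $\Gamma$. It is an arithmetic subgroup. If $W$ has signature $(m,1)$, then $\bH_W$ denotes the space of negative lines in $W_\bR$. This is a hyperbolic $m$-space of curvature $-1$, on which $\Gamma_W$ acts cocompactly.

Let $\bA_f$ be the ring of finite adeles of $F$. For an $F$-group $G$, the congruence topology on $G(F)$ is the one induced from $G(\bA_f)$. A congruence subgroup is the intersection of $G(F)$ with a compact open subgroup.

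\begin{theorem}[Congruence subgroup property]\label{T:CSP}
Suppose $W$ has signature $(m,2)$ with $m\geq3$, and let $G=\Spin(W)$. Then $G(F)$ is dense in $G(\bA_f)$, and every arithmetic subgroup of $G(F)$ contains a congruence subgroup.
\end{theorem}

The first claim is strong approximation. The second is due to Kneser \cite{Kn} when $\dim W\geq8$, which suffices for Theorem~\ref{T:NoCovers}. For the remaining dimensions it follows from work of Rapinchuk and Tomanov together with \cite{PR}; see the survey \cite{PRsurvey}.

In the next three statements $W$ has signature $(2,1)$ and $H=\Spin(W)$. So $H$ is the norm one group of a quaternion algebra over $F$ that splits at exactly one real place.

\begin{theorem}[Metaplectic kernel]\label{T:Meta}
If a topological central extension of $H(\bA_f)$ by $\bR/\bZ$ splits over the abstract subgroup $H(F)$, then it has a continuous splitting.
\end{theorem}

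This is a case of the Main Theorem of \cite{PR}. It applies because $H(\bR)\cong\SL_2(\bR)$ is not simply connected.

\begin{theorem}\label{T:Commutator}
The commutator subgroup of $H(F)$ is open in the congruence topology.
\end{theorem}

This was proved by Platonov and Rapinchuk; see \cite[Chapter 9]{PlR} and, for all noncentral normal subgroups, \cite{Ma}.

\begin{theorem}\label{T:Selberg}
If an arithmetic subgroup $\Lambda\subset H(F)$ contains a congruence subgroup, then the first nonzero eigenvalue of the Laplacian on $\Lambda\backslash\bH_W$ is at least $2/9$.
\end{theorem}

This follows from the Jacquet--Langlands correspondence \cite{JL} and the bound of Blomer and Brumley \cite{BB}, which give $\frac14-(\frac7{64})^2$.

\section{Strips and walls}\label{S:Strips}

In this section $D$ is nonempty and smooth, and $n\geq4$. Our goal is to find a strip that has at least one wall, and whose walls are pairwise disjoint.

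Let $y,z\in S$ with $y\neq\pm z$. Since $X_y$ and $X_z$ are disjoint, the span of $y$ and $z$ is not positive definite. It is nondegenerate, being defined over $F$. So $|(y,z)|>1$, and we can define $d(y,z)>0$ by
$$\cosh d(y,z)=|(y,z)|.$$
The function $d$ takes only finitely many values in any bounded interval. Indeed, $S$ is obtained by normalizing finitely many $\Gamma$-orbits in $V$. The inner products of vectors in these orbits lie in a fixed fractional ideal, and are bounded at the definite places.

\subsection{Strips}\label{SS:Strips}

Let $w,w'\in S$ with $(w,w')=\cosh d>1$. Let $U\subset V$ be the orthogonal complement of their span. It has signature $(n-1,1)$. Write $w'=w\cosh d+f\sinh d$, where $f\perp w$ and $(f,f)=-1$, and put
$$p_t=w\cosh t+f\sinh t,\qquad f_t=w\sinh t+f\cosh t.$$
Then $(p_t,p_\tau)=\cosh(\tau-t)$ and $(p_t,f_\tau)=\sinh(\tau-t)$. The \emph{strip} of $(w,w')$ is the image of the embedding
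$$\bH_U\times[0,d]\to X,\qquad (a,t)\mapsto a\oplus\bR f_t.$$
We identify it with $\bH_U\times[0,d]$. The group $\Spin(U)$ acts on the first factor and fixes the second. The strip meets $X_w$ in $\bH_U\times\{0\}$, and meets $X_{w'}$ in $\bH_U\times\{d\}$.

Suppose that another hyperplane $X_y\subset\cH$ contains a point $(a,t)$ of the strip. Then $0<t<d$. The vector $y$ is orthogonal to $a$ and $f_t$, so after possibly changing its sign we have
\begin{equation}\label{E:y}
y=c\,p_t+s\,u,\qquad c>0,\quad s\geq0,\quad c^2+s^2=1,
\end{equation}
with $u\in U_\bR$ and $(u,u)=1$. Here $c\neq0$ because $(y,w)\neq0$.

\begin{definition}
We say $y$ \emph{crosses} $(w,w')$ if $\pm y$ has the form \eqref{E:y} with $0<t<d$ and $s>0$. The hyperplane $u^\perp$ of $\bH_U$ is then called the \emph{wall} of $y$.
\end{definition}

If $s=0$, then $X_y$ contains all of $\bH_U\times\{t\}$. If $s>0$, then $X_y$ meets the strip in $u^\perp\times\{t\}$, and it does so transversely. To see this, represent $a$ by a vector of norm $-1$. The two real equations for $X_y$ then restrict, at the point $(a,\tau)$, to $s\,(u,a)=0$ and $c\sinh(\tau-t)=0$.

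\subsection{Existence of crossings}

Crossings occur when the triangle inequality fails for $d$.

\begin{lemma}\label{L:Triangle}
Suppose the pairwise inner products of $w,y,w'\in S$ are greater than $1$, and $d(w,w')>d(w,y)+d(y,w')$. Then $y$ crosses $(w,w')$.
\end{lemma}

\begin{proof}
Put $A=d(w,y)$, $B=d(y,w')$ and $d=d(w,w')$. The function $\cosh t/\cosh(d-t)$ is less than $\cosh A/\cosh B$ at $t=A$, and greater at $t=d-B$. Choose $t\in(A,d-B)$ where they are equal, and let $c=\cosh A/\cosh t<1$. Then $c\,p_t$ and $y$ have the same inner products with $w=p_0$ and $w'=p_d$. So $y-c\,p_t$ lies in $U_\bR$, and its norm is $1-c^2>0$.
\end{proof}

\begin{lemma}\label{L:Exists}
Some pair of vectors in $S$ is crossed by a third.
\end{lemma}

\begin{proof}
The lattice $\Gamma$ preserves no line in $V_\bR$, so there are $y,w\in S$ with $(y,w)=\cosh A>1$. Write $w=y\cosh A+e\sinh A$, where $e\perp y$ and $(e,e)=-1$.

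Since $y^\perp$ has signature $(n-1,2)$, it contains a plane $R$ of signature $(1,1)$ onto which $e$ projects to a positive vector. For example, by Witt's theorem we can write $e=e_1+\sqrt2\,e_3$ for mutually orthogonal vectors $e_1,e_2,e_3\in y^\perp$ of norms $1,-1,-1$, and take $R=\langle e_1,e_2\rangle$. The condition is open, so we may assume that $R$ is defined over $F$.

As $\Gamma_R$ is cocompact on the line $\bH_R$, there is an element $\gamma\in\Gamma$ that fixes $R^\perp$ and has eigenvalues $\exp(\pm\ell)$ on $R$, with $\ell>0$. Writing $e_R$ for the projection of $e$, we have
$$(e,\gamma^je)=(e_R,e_R)\cosh(j\ell)+\text{constant}\longrightarrow+\infty.$$
Hence $(w,\gamma^jw)\to+\infty$, while $(y,\gamma^jw)=\cosh A$. For large $j$, Lemma~\ref{L:Triangle} shows that $y$ crosses $(w,\gamma^jw)$.
\end{proof}

\subsection{The shortest crossed strip}

\begin{proposition}\label{P:Strip}
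Among all pairs that are crossed by some element of $S$, choose $(w,w')$ with $d=d(w,w')$ minimal. Then:
\begin{enumerate}
\item If $y\in S$ and $X_y$ meets $\bH_U\times(0,d)$, then $y$ crosses $(w,w')$.
\item If $y,y'\in S$ both cross $(w,w')$ and $y\neq\pm y'$, then their walls are disjoint, and at distance at least $d(y,y')$ from each other.
\end{enumerate}
\end{proposition}

\begin{proof}
If (1) fails, then $p_t\in S$ for some $t\in(0,d)$. The hyperplane $X_{p_t}$ cuts the strip into the strips of $(w,p_t)$ and $(p_t,w')$. A vector crossing $(w,w')$ has hyperplane disjoint from $X_{p_t}$, so it crosses one of these two pairs. This contradicts minimality.

For (2), write $y=c\,p_t+s\,u$ and $y'=c'p_{t'}+s'u'$ as in \eqref{E:y}, and put $E=d(y,y')$. We must show that $|(u,u')|\geq\cosh E$. We have
\begin{equation}\label{E:product}
(y,y')=cc'\cosh(t'-t)+ss'(u,u').
\end{equation}
If $(y,y')<0$ the claim follows at once, since $0<ss'\leq1$. So assume that $(y,y')=\cosh E$.

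By exchanging $y$ and $y'$ we may assume $c\leq c'$. By then exchanging $w$ and $w'$ we may assume $t\leq t'$. We have
$$\cosh d(w,y)=c\cosh t>1,\qquad \cosh d(w,y')=c'\cosh t'\geq c\cosh t'.$$
For $\tau\geq t$, the derivative of $\arccosh(c\cosh\tau)$ is
$$\Bigl(\frac{c^2\cosh^2\tau-c^2}{c^2\cosh^2\tau-1}\Bigr)^{1/2}\geq1.$$
Therefore $d(w,y')-d(w,y)\geq t'-t$.

On the other hand $d(w,y')<t'<d$, so by minimality $y$ does not cross $(w,y')$. Lemma~\ref{L:Triangle} gives $d(w,y')\leq d(w,y)+E$, and we conclude that $t'-t\leq E$. Since $cc'+ss'\leq1$, equation \eqref{E:product} now gives
\[ss'(u,u')\geq(1-cc')\cosh E\geq ss'\cosh E.\qedhere\]
\end{proof}

\section{Covers near the end of a strip}\label{S:Ends}

In this section we show that near the end of a strip, a finite cover is controlled by congruence conditions along every hyperbolic plane defined over $F$.

We keep the notation of Section~\ref{SS:Strips}, with $n\geq4$. Let $T$ be the set of points of $X-X_w$ within some fixed distance of $X_w$. Choose $\epsilon>0$ so small that $\bH_U\times\{\epsilon\}\subset T$. This slice is simply connected, so a covering space of $T$ restricts over it to a disjoint union of sheets. If the covering is $\Gamma_{w^\perp}$-equivariant, then $\Gamma_U$ permutes these sheets.

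\begin{proposition}\label{P:Congruence}
Let $\cY\to T$ be a $\Gamma_{w^\perp}$-equivariant finite covering, and let $W\subset U$ be an $F$-subspace of signature $(2,1)$. Then $\Gamma_W$ contains a congruence subgroup of $\Spin(W)$ that preserves every sheet of $\cY$ over $\bH_U\times\{\epsilon\}$.
\end{proposition}

\begin{proof}
Let $G=\Spin(w^\perp)$ and $H=\Spin(W)$. The space $T$ is homotopy equivalent to a circle, and the connected group $G(\bR)$ acts on it. Let $\widetilde T$ be its universal cover. Let $\widetilde G$ be the group of pairs consisting of an element of $G(F)$ and a lift of its action to $\widetilde T$. This is a central extension
$$1\to\bZ\to\widetilde G\to G(F)\to1.$$
Write $\widetilde\Gamma$ for the preimage of $\Gamma_{w^\perp}$. It permutes the finitely many sheets of the pullback of $\cY$ to $\widetilde T$. Call this permutation representation $\psi$.

Fix a lift of $\bH_U\times\{\epsilon\}$ to $\widetilde T$. Each element of $H(F)$ has a unique lift preserving it, and this defines a homomorphism $\sigma:H(F)\to\widetilde G$. The action of $\Gamma_W$ on the sheets over $\bH_U\times\{\epsilon\}$ is $\psi\circ\sigma$. So we must show that $\sigma^{-1}(\ker\psi)$ contains a congruence subgroup.

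Since $\widetilde G$ commensurates $\widetilde\Gamma$, the finite index subgroups of $\widetilde\Gamma$ form a basis of neighborhoods of the identity for a group topology on $\widetilde G$. Let $E$ be the Hausdorff completion. It contains the profinite completion of $\widetilde\Gamma$ as an open subgroup, and $\psi$ extends continuously to this subgroup. Let $K\subset E$ be the kernel of the extended map. It is open, and its preimage in $\widetilde G$ is $\ker\psi$.

Let $Z\subset E$ be the closure of the image of $\bZ$. It is central and procyclic. The quotient $E/Z$ is the completion of $G(F)$ with respect to its arithmetic subgroups, which is $G(\bA_f)$ by Theorem~\ref{T:CSP}. So $E/(Z\cap K)$ is a topological central extension of $G(\bA_f)$ by the finite cyclic group $C=Z/(Z\cap K)$.

Restrict this extension to $H(\bA_f)$, and push it out along an embedding $C\subset\bR/\bZ$. The resulting extension is split over $H(F)$ by $\sigma$. By Theorem~\ref{T:Meta} it has a continuous splitting. On $H(F)$ the two splittings differ by a homomorphism to $\bR/\bZ$, which has open kernel by Theorem~\ref{T:Commutator}. Hence the map $H(F)\to E/(Z\cap K)$ induced by $\sigma$ is continuous for the congruence topology. The preimage of the open subgroup $K/(Z\cap K)$ is $\sigma^{-1}(\ker\psi)$, which therefore contains a congruence subgroup.
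\end{proof}

\section{Separating hypersurfaces}\label{S:Separating}

In this section we give two estimates for the first nonzero eigenvalue $\lambda_1$ of a closed hyperbolic manifold of dimension $k\geq3$.

\subsection{A lower bound}

Let $U\subset V$ have signature $(k,1)$, let $\Delta$ have finite index in $\Gamma_U$, and let $\Sigma=\Delta\backslash\bH_U$. Throughout this subsection, $W$ ranges over the $F$-subspaces of $U$ of signature $(2,1)$. We put $\Delta_W=\Delta\cap\Gamma_W$.

\begin{proposition}\label{P:Lower}
If every $\Delta_W$ contains a congruence subgroup of $\Spin(W)$, then $\lambda_1(\Sigma)\geq k/9$.
\end{proposition}

We need a well-known equidistribution statement. We include a proof, along the lines of \cite{BS}, because $\Delta$ itself is not assumed to be a congruence subgroup.

Let $\cG$ be the identity component of the isometry group of $\bH_U$, and regard $\Delta\backslash\cG$ as the oriented frame bundle of $\Sigma$. Let $m$ be its invariant probability measure, and let $L\subset\cG$ be the stabilizer of the hyperbolic plane tangent to the first two vectors of a base frame. The frames whose first two vectors are tangent to $\bH_W$ project to a compact $L$-orbit. Let $m_W$ be the $L$-invariant probability measure on this orbit.

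\begin{lemma}\label{L:Equidistribution}
The measure $m$ is a weak-$*$ limit of measures $m_W$.
\end{lemma}

\begin{proof}
We first show that $m$ lies in the closed convex hull of the $m_W$. If not, there is a Lipschitz function $u$ on $\Delta\backslash\cG$ with $m(u)=-1$ and $m_W(u)\geq0$ for all $W$. Here we use a left invariant Riemannian metric on $\cG$. The functions with these properties and a given Lipschitz bound form a compact set in the uniform norm. Choose $u$ in this set with least $L^2$ norm, and view it as a function on $\cG$.

Let $g\in\Spin(U)(F)$. Since $g$ commensurates $\Delta$, there are only finitely many functions $x\mapsto u(g\gamma x)$ with $\gamma\in\Delta$. They are all invariant under a finite index subgroup of $\Delta$, and each has the same mean, mean square and Lipschitz constant as $u$. Their average is $\Delta$-invariant. Its $m_W$-integral is an average of the numbers $m_{g\gamma W}(u)$, so is nonnegative. By minimality and the strict convexity of the $L^2$ norm, these functions all coincide. That is, $u$ is invariant under $g\Delta g^{-1}$.

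The closed subgroup of $\cG$ generated by all the $g\Delta g^{-1}$ is nontrivial, and is normalized by the dense image of $\Spin(U)(F)$. Since $\cG$ is simple, this subgroup is $\cG$. So $u$ is constant, which is a contradiction.

By Moore's theorem, $m$ is $L$-ergodic. It is therefore an extreme point of the closed convex hull of the $m_W$. By Milman's converse to the Krein--Milman theorem, it lies in the closure of the set of $m_W$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Lower}]
Let $h$ be a smooth function on $\Sigma$. On the frame bundle, let $\eta$ be the sum of the squares of the derivatives of $h$ along the first two vectors of the frame. Applying Theorem~\ref{T:Selberg} to the pullback of $h$ to the connected surface $\Delta_W\backslash\bH_W$ gives
$$m_W(\eta)\geq\tfrac29\bigl(m_W(h^2)-m_W(h)^2\bigr).$$
By Lemma~\ref{L:Equidistribution}, the same holds with $m$ in place of $m_W$. Averaging over the frames at each point gives $m(\eta)=\frac2k\,m(|\nabla h|^2)$, and the result follows.
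\end{proof}

\subsection{An upper bound}

No arithmetic is used in this subsection.

\begin{proposition}\label{P:Upper}
Let $\Sigma$ be a closed connected hyperbolic $k$-manifold. Suppose $\Sigma$ is disconnected by a closed embedded totally geodesic hypersurface, which may have several components. Assume that $k\geq29$, or that $k\geq3$ and the hyperplanes of $\bH^k$ lying over the hypersurface are pairwise at distance at least $4$. Then $\lambda_1(\Sigma)<k/9$.
\end{proposition}

Let $\Omega$ be a compact hyperbolic $k$-manifold with nonempty totally geodesic boundary. Call $x\in\partial\Omega$ \emph{$b$-good} if the inward normal segment of length $b$ at $x$ stays in $\Omega$ and ends at distance $b$ from $\partial\Omega$.

\begin{lemma}\label{L:Collar}
Suppose $k\geq3$ and $\theta=2\tanh b<1$. Then the points that are not $b$-good make up at most a fraction $\theta^{k-2}$ of the volume of $\partial\Omega$.
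\end{lemma}

\begin{proof}
The universal cover of $\Omega$ is the complement in $\bH^k$ of a family of disjoint open half-spaces. Let $P_0$ and $P_1$ be two of its boundary hyperplanes, at distance $\ell>0$. For $x\in P_0$, let $\rho$ be the distance from $x$ to the foot of their common perpendicular.

Consider the hyperplane orthogonal to the common perpendicular at distance $r$ from $P_0$. By the formula for a Lambert quadrilateral, the inward normal ray at $x$ meets it at the time $\tau$ given by $\tanh\tau=\tanh r\cosh\rho$, if there is such a $\tau$. Taking $r=\ell$, the ray meets $P_1$ exactly when $x$ lies in the ball
$$B=\{\cosh\rho<\coth\ell\}\subset P_0.$$
A ray that enters one of the half-spaces never leaves it, so these balls are disjoint as $P_1$ varies. A deck transformation preserving such a ball fixes its center, and so is trivial. Thus the balls descend to disjoint embedded balls in $\partial\Omega$, as in \cite{Ba}.

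If $x$ is not $b$-good, then before time $b$ its normal ray meets the bisector of $P_0$ and some $P_1$. Taking $r=\ell/2$, we get
$$\cosh\rho<\tanh b\,\coth(\ell/2)\leq\theta\coth\ell.$$
So $x$ lies in a smaller ball concentric with $B$, and it remains to compare their volumes. Up to a constant, the ball $\{\cosh\rho<C\}$ in $\bH^{k-1}$ has volume $\int_1^C(\xi^2-1)^{(k-3)/2}d\xi$. When $\theta C>1$, rescaling the variable gives
\[\int_1^{\theta C}(\xi^2-1)^{\frac{k-3}2}d\xi=\theta\int_{1/\theta}^{C}(\theta^2\xi^2-1)^{\frac{k-3}2}d\xi\leq\theta^{k-2}\int_1^{C}(\xi^2-1)^{\frac{k-3}2}d\xi.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Upper}]
Cutting $\Sigma$ along the hypersurface gives at least two pieces $\Omega$ as above. By the min-max principle, it suffices to find on each piece a nonzero Lipschitz function that vanishes on the boundary and has Rayleigh quotient less than $k/9$.

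Fix $0<a<b$, and suppose that the $b$-good points make up at least a fraction $\kappa$ of $\partial\Omega$. Let $h$ be the minimum of $a$ and the distance to $\partial\Omega$. The normal exponential map has Jacobian $\cosh^{k-1}r$ at distance $r$. It is injective on the product of the $b$-good set with $[0,b)$. Hence
\begin{equation}\label{E:Rayleigh}
\frac{\int_\Omega|\nabla h|^2}{\int_\Omega h^2}\leq\frac{1}{\kappa a^2}\cdot\frac{\int_0^a\cosh^{k-1}r\,dr}{\int_a^b\cosh^{k-1}r\,dr}.
\end{equation}
The ratio of integrals on the right decreases as $k$ increases. So in each case it is enough to consider the smallest $k$.

\runin{Case 1: $k\geq29$.} Take $a=0.3$ and $b=0.5$. Since $(2\tanh0.5)^{27}<0.12$, Lemma~\ref{L:Collar} allows $\kappa=0.88$. The function $\cosh^{28}r$ is convex. Its values at $0.1$, $0.2$, $0.3$ are less than $1.16$, $1.75$, $3.47$, and its values at $0.35$, $0.45$ are greater than $5.37$, $15.55$. The trapezoid and midpoint rules therefore give
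$$\int_0^{0.3}\cosh^{28}r\,dr<0.52,\qquad\int_{0.3}^{0.5}\cosh^{28}r\,dr>2.09.$$
So \eqref{E:Rayleigh} is less than $0.52/(0.88\cdot0.09\cdot2.09)<3.15<29/9$.

\runin{Case 2: The hyperplanes are at least $4$ apart.} Take $a=1$ and $b=2$. Every boundary point is $2$-good, so $\kappa=1$. Since $\int_0^1\cosh^2r\,dr<1.5$ and $\int_1^2\cosh^2r\,dr>6$, the quotient \eqref{E:Rayleigh} is less than $1/4<3/9$.
\end{proof}

\section{Proof of the main theorem}\label{S:Final}

In this section we put the pieces together, and then deduce the other statements in the introduction.

\subsection{From a branched cover to a separating hypersurface}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Suppose that some finite covering of $M-D$ does not extend to $M$. It does extend across every component of $D$ whose meridian has trivial monodromy. Discarding these components preserves the hypotheses. So we may assume that $D$ is nonempty and that every meridian has nontrivial monodromy. Pulling back gives a $\Gamma$-equivariant finite covering $\cY\to X-\cH$.

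Let $\bH_U\times[0,d]$ be the strip provided by Lemma~\ref{L:Exists} and Proposition~\ref{P:Strip}. Since $D$ is compact and smooth, $X_w$ and $X_{w'}$ have uniform neighborhoods that meet no other hyperplane in $\cH$. Choose $\epsilon>0$ so small that these neighborhoods contain $\bH_U\times[0,\epsilon]$ and $\bH_U\times[d-\epsilon,d]$ respectively. Let $I$ and $I'$ be the sets of sheets of $\cY$ over $\bH_U\times\{\epsilon\}$ and $\bH_U\times\{d-\epsilon\}$.

Let $\Delta\subset\Gamma_U$ be the finite index subgroup acting trivially on $I$ and $I'$, and put $\Sigma=\Delta\backslash\bH_U$. Since $\Gamma$ is torsion-free, this is a closed hyperbolic manifold, of dimension $k=n-1$. Apply Proposition~\ref{P:Congruence} at both ends of the strip. It shows that $\Delta_W$ contains a congruence subgroup for every $F$-subspace $W\subset U$ of signature $(2,1)$. So Proposition~\ref{P:Lower} gives
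\begin{equation}\label{E:Gap}
\lambda_1(\Sigma)\geq k/9.
\end{equation}

The walls form a nonempty $\Delta$-invariant family of hyperplanes in $\bH_U$. It is locally finite because $\cH$ is. By Proposition~\ref{P:Strip}(2), distinct hyperplanes of $\cH$ have disjoint walls. So the walls descend to a closed embedded totally geodesic hypersurface in $\Sigma$. We claim that it disconnects $\Sigma$.

If $a\in\bH_U$ lies on no wall, then the segment $\{a\}\times[\epsilon,d-\epsilon]$ misses $\cH$, by Proposition~\ref{P:Strip}(1). Lifting it to $\cY$ defines a bijection
$$\beta(a):I\to I'.$$
The function $\beta$ is locally constant on the complement of the walls, and it is $\Delta$-invariant by the definition of $\Delta$. Now let $[a,a']$ be a short segment that passes transversely through one wall and meets no other. The rectangle $[a,a']\times[\epsilon,d-\epsilon]$ meets $\cH$ transversely in a single interior point. Its boundary is therefore a meridian. The monodromy around this boundary is $\beta(a')^{-1}\beta(a)$, so $\beta(a)\neq\beta(a')$. Thus $\beta$ descends to a locally constant, nonconstant function on the complement of the hypersurface, which proves the claim.

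Under \ref{Large} we have $k\geq29$. Under \ref{Wide} we have $k\geq3$, and Proposition~\ref{P:Strip}(2) shows that the walls are at least $4$ apart. In both cases Proposition~\ref{P:Upper} contradicts \eqref{E:Gap}.

Hence every finite quotient of $\pi_1(M-D)$ factors through $\pi_1(M)$. Since $\pi_1(M-D)\to\pi_1(M)$ is surjective, this is equivalent to the statement about profinite completions.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem~\ref{T:NoCovers}]
By Theorem~\ref{T:main}, the restriction of the cover to $M-D$ extends to a finite \'etale cover of $M$. This extension agrees with the given cover, since both are the normalization of $M$ in the same function field.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
Part (1) follows from Theorem~\ref{T:main} because $\Gamma$ is residually finite. Part (2) follows from (1) and Malcev's theorem that finitely generated linear groups are residually finite. For (3), note that $M'$ and the preimage $D'$ of $D$ again satisfy the hypotheses of Theorem~\ref{T:main}. In the Gysin sequence
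$$H^1(M'-D';\bF_p)\to H^0(D';\bF_p)\to H^2(M';\bF_p),$$
the first map is evaluation on meridians, which is zero by (1). So the second map is injective.
\end{proof}

\begin{remark}\label{R:Smooth}
Every $M$ has finite covers branched along singular totally geodesic divisors. Indeed, there are infinitely many irreducible totally geodesic divisors in $M$, while $H^2(M;\bF_p)$ is finite. A linear relation among their classes gives a cyclic cover of degree $p$, branched along those that occur in the relation.
\end{remark}

\subsection{The standard examples}\label{SS:Example}

Let $F=\bQ(\sqrt2)$ and $n\geq4$, and consider the form
$$x_1^2+\dots+x_n^2-\sqrt2\,(x_{n+1}^2+x_{n+2}^2).$$
Let $\Gamma$ consist of the matrices over $\bZ[\sqrt2]$ in the identity component of $\SO(V_\bR)$ that are congruent to the identity modulo an integer $N\geq4$. Let $v$ be the first basis vector, and let $D$ be the image of $X_v$.

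For $\gamma\in\Gamma$ put $t=(\gamma v,v)$. Then
$$2-2t=(\gamma v-v,\gamma v-v)\in N^2\bZ[\sqrt2].$$
If $\gamma v\neq v$, this number is nonzero, so its field norm has absolute value at least $N^4$. Its Galois conjugate lies in $[0,4]$, because the conjugate form is definite. Therefore
$$|t|\geq N^4/8-1\geq31>\cosh4.$$
So $D$ is smooth and satisfies \ref{Wide}. Theorem~\ref{T:main} and Corollary~\ref{C:main} thus apply to these examples for all $n\geq4$ and all $N\geq4$.

\end{document}
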